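\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{bcs}{The Brezis--Coron--Struwe Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sn}{{\mathbb S^n}}
\newcommand{\Hy}{\mathbb H^{n-1}}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\bV}{\mathbf V}
\newcommand{\A}{\mathsf A}
\newcommand{\Mob}{\textup{M\"ob}_+(\mathbb S^n)}
\newcommand{\mob}{\mathfrak{mob}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\dv}{div}

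\begin{document}

\title[Bubbling and the failure of energy quantization]
{Bubbling and the failure of energy quantization\\ for the $H$-system in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the conformally invariant $H$-system
\[
\Delta_nu+n^{n/2}\,\partial_{\tau_1}u\wedge\dots\wedge\partial_{\tau_n}u=0\,,\qquad u\colon\mathbb S^n\to\mathbb R^{n+1},
\]
in every dimension $n\geq3$. We prove that the planar bubbling theorem of Brezis--Coron and Struwe persists: Palais--Smale sequences split into a solution and finitely many bubbles, with no loss of energy. The planar classification of bubbles, on the other hand, fails. For every $E\geq1$ there is a non-conformal bubble with energy in $[E,E+C_nE^{-1/4}]$, so the energy is not quantized. This settles two problems left open by Guerra, Lamy and Zemas. We also show that M\"obius maps are the only conformal bubbles, and we prove an optimal stability estimate for the M\"obius group among approximate solutions.
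\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the loss of compactness in the $H$-system and the structure of its entire solutions. A map $u\in W^{1,n}(\Sn;\R^{n+1})$ solves the \emph{$H$-system} if
\begin{equation}\label{eq:H}
\dv\big(|\nabla u|^{n-2}\nabla u\big)+n^{n/2}J(u)=0\,,\qquad J(u):=\partial_{\tau_1}u\wedge\dots\wedge\partial_{\tau_n}u\,,
\end{equation}
in the sense of distributions; see Section~\ref{sec:notation} for the notation. Any other positive constant in front of $J(u)$ reduces to this one by scaling. Solutions are the critical points of
\[
\F:=\frac{\D}{n}-\frac{\V}{n+1}\,,\qquad
\D(u):=\fint_{\Sn}\Big(\frac{|\nabla u|^2}{n}\Big)^{n/2},\qquad
\V(u):=\fint_{\Sn}\langle u,J(u)\rangle\,.
\]
A non-constant solution is called a \emph{bubble}, and $\D$ is its \emph{energy}. By stereographic projection, bubbles are the same as non-constant finite-energy solutions on $\R^n$. The system is invariant under the group $\Mob$ of orientation-preserving M\"obius transformations. The maps $y_0+\phi$, with $y_0\in\R^{n+1}$ and $\phi\in\Mob$, are bubbles of energy one, and we call them \emph{round}.

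In two dimensions both the bubbles and the way in which they form have been understood since the works \cite{BC,Struwe}.

\begin{bcs}
Let $n=2$.
\begin{enumerate}
\item Along a subsequence, a bounded Palais--Smale sequence for the Dirichlet problem on the disc is the sum of a solution, finitely many concentrating bubbles, and a remainder whose energy tends to zero.
\item Every bubble is a translate of a rational map $\mathbb S^2\to\mathbb S^2$. In particular it is weakly conformal, and its energy is an integer.
\end{enumerate}
\end{bcs}

For $n\geq3$ neither statement was known. Guerra, Lamy and Zemas \cite[Section 1.2]{GLZ} identify these as the two obstacles to the stability theory of the M\"obius group in higher dimensions. They note that even the finiteness of the concentration set of a Palais--Smale sequence is open, and they regard the conformality of solutions as the deeper of the two questions. They were able to avoid both by working with almost minimizers of the quotient
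\[
\Q(u):=\frac{\D(u)^{n+1}}{\V(u)^n}\,,\qquad \V(u)>0\,,
\]
for which they proved compactness and an optimal stability estimate. (Their maps go from $\mathbb S^{n-1}$ to $\R^n$, so their $n$ is our $n+1$.)

\subsection{Main results}
From now on $n\geq3$. We show that (i) holds in every dimension and that (ii) fails in every dimension.

Let $X$ be the space $W^{1,n}(\Sn;\R^{n+1})$ modulo constants, with norm $\|u\|:=\|\nabla u\|_{L^n}$. For $\Omega\subset\Sn$ open, let $X(\Omega)$ be the closure in $X$ of $C_c^\infty(\Omega;\R^{n+1})$. A \emph{Palais--Smale sequence on $\Omega$} is a bounded sequence $(u_j)\subset X$ such that
\[
\|\F'(u_j)\|_{X(\Omega)^*}\to0\qquad\text{and}\qquad (\nabla u_j)\text{ converges strongly in }L^n(\Sn\setminus\Omega)\,.
\]
The second condition is empty if $\Omega=\Sn$. After extending the boundary data, the definition also covers the Dirichlet problem on smooth bounded domains of $\R^n$. We write $\phi_j\to\infty$ if $(\phi_j)$ leaves every compact subset of $\Mob$.

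\begin{theorem}[Bubbling]\label{thm:bubbling}
Let $\Omega$ be $\Sn$ or a smooth domain in $\Sn$, and let $(u_j)$ be a Palais--Smale sequence on $\Omega$. Along a subsequence, there are a map $u\in X$ solving \eqref{eq:H} in $\Omega$, bubbles $\omega_1,\dots,\omega_N$ with $N\geq0$, and maps $\phi_{i,j}\in\Mob$ such that, as $j\to\infty$,
\[
\Big\|u_j-u-\sum_{i=1}^N\omega_i\circ\phi_{i,j}^{-1}\Big\|\to0\,,\qquad
\D(u_j)\to\D(u)+\sum_{i=1}^N\D(\omega_i)\,.
\]
Moreover $\phi_{i,j}\to\infty$ and $\phi_{i,j}^{-1}\circ\phi_{l,j}\to\infty$ for $i\neq l$, and there are points $\xi_i\in\Sn$ such that
\[
|\nabla u_j|^n\,\mathcal H^n\overset{*}{\wto}|\nabla u|^n\,\mathcal H^n+\sum_{i=1}^N\Big(\int_{\Sn}|\nabla\omega_i|^n\Big)\delta_{\xi_i}\,.
\]
\end{theorem}

The energy lost in the limit is thus a finite sum of energies of bubbles. For $n=2$ these energies are the positive integers. In higher dimensions they become dense at infinity.

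\begin{theorem}[Failure of conformality and of quantization]\label{thm:dense}
There is a constant $C_n>0$ with the following property. For every $E\geq1$ there is a bubble $\omega$ which is not weakly conformal and satisfies
\[
E\leq\D(\omega)\leq E+C_nE^{-1/4}\,.
\]
\end{theorem}

In particular, the energies of bubbles lie in no discrete subgroup of $\R$, and for large $E$ at least $c_nE^{5/4}$ of them are smaller than $E$. The round bubbles can still be singled out within this large family.

\begin{theorem}[Rigidity]\label{thm:rigid}
For a bubble $\omega$ the following are equivalent:
\begin{enumerate}
\item $\omega$ is round;
\item $\omega$ is weakly conformal;
\item $\omega$ is a local minimizer of $\Q$ in $X$.
\end{enumerate}
\end{theorem}

Finally, near the lowest energy level Theorem~\ref{thm:bubbling} has a sharp quantitative form.

\begin{theorem}[Optimal stability for approximate solutions]\label{thm:stab}
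There are $\varepsilon_n,C_n>0$ such that every $u\in X$ with $\frac12\leq\D(u)\leq1+\varepsilon_n$ satisfies
\begin{equation}\label{eq:stab}
\inf_{\phi\in\Mob}\|\nabla u-\nabla\phi\|_{L^n}^{n-1}\leq C_n\|\F'(u)\|_{X^*}\,.
\end{equation}
In particular, every bubble with energy at most $1+\varepsilon_n$ is round.
\end{theorem}

The exponent $n-1$ cannot be lowered, and \eqref{eq:stab} implies the main theorem of \cite{GLZ}; see Remarks~\ref{rmk:opt} and \ref{rmk:GLZ}. We do not determine the least energy of a bubble which is not round.

\subsection{Proof of Theorem \ref{thm:bubbling} and relation to the planar theory}
The planar analysis relies on Wente's $L^\infty$ estimate, which has no analogue for the $n$-Laplacian \cite{Firoozye}. For $n\geq3$ it was known that weak limits of Palais--Smale sequences are solutions and that the gradients converge in $L^q$ for $q<n$; see Strzelecki and Zatorska-Goldstein \cite{SZ}, and also \cite{HLM,GLZ}.

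We use no $L^\infty$ information on the sequence. Instead we prove that $\F'$ is asymptotically additive in the norm of $X^*$, so that subtracting a weak limit from a Palais--Smale sequence produces another one. For the term $\D'$ this is the Brezis--Lieb argument \cite{BL}, which Mercuri and Willem \cite{MW} used in the same way for the critical $p$-Laplace equation. For the term $\V'$ it follows from the symmetry of the multilinear form associated with $\V$, which lets us remove the derivative from whichever factor converges weakly to zero. The Hardy space estimate of \cite{CLMS} then locates the bubbles.

Concentration at $\partial\Omega$ raises a further issue. For $n=2$ solutions on a half-space are excluded by Wente's theorem \cite{Wente}, whose proof uses unique continuation. That tool is not available for the degenerate system \eqref{eq:H}. We show instead that any such solution, extended by zero, is itself a bubble.

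\subsection{Twisted bubbles and the proof of Theorem \ref{thm:dense}}
Symmetry is a classical way to produce solutions of conformally invariant problems; see Ding \cite{Ding} for the Yamabe equation and Xu and Yang \cite{XY} for $n$-harmonic maps. Writing $\R^{n+1}=\C\times\C\times\R^{n-3}$, with angles $\theta_1,\theta_2$ in the two complex planes, we minimize $\Q$ among maps
\[
u=\big(a\,e^{ik\theta_1},\ b\,e^{i(m\theta_1+\theta_2)},\ f\big)\,,
\]
where $a,b$ are real and $a,b,f$ do not depend on the angles. The twist $m\geq1$ rules out conformality. For $m\leq k$ the minimum $E(k,m)$ is of order $k$, and $E(k+1,1)-E(k,1)$ is bounded from above.

The main point is that for large $k$ an additional twist costs very little energy, though not zero. More precisely, we prove that
\[
E(k,m+1)-E(k,m)\lesssim\Big(\frac mk\Big)^{1/2}\qquad\text{and}\qquad E(k,m)-E(k,1)\gtrsim\frac{m^2-1}{k}\,.
\]
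Hence about $\sqrt k$ small steps in $m$ cover one step in $k$. The first inequality requires decay of $b$ away from $\{z_2=0\}$, uniformly in $k$. We obtain it from a weighted estimate in the spirit of Agmon \cite{Agmon}, which needs no control of the degenerate coefficient $|\nabla u|^{n-2}$.

\subsection{Rigidity and quantitative stability}
The implication (ii)$\Rightarrow$(i) in Theorem~\ref{thm:rigid} rests on the local classification of conformally flat hypersurfaces with constant mean curvature \cite{Cartan,dCD,dRT}. The implication (iii)$\Rightarrow$(i) is a parametric counterpart of the theorem of Barbosa and do Carmo \cite{BdC}. We prove it by averaging over conformal deformations of the target, a device familiar from harmonic maps \cite{Leung}.

Theorem~\ref{thm:stab} is analogous to the estimate of Liu and Zhang \cite{LiuZhang} for critical points of the Sobolev inequality. Theorem~\ref{thm:bubbling} reduces it to a local statement. We derive the latter from the linear estimate of Luckhaus and Zemas \cite{LZ} by a compactness argument of the kind used in \cite{FZ,GLZ,LiuZhang}.

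\subsection{Outline of the paper}
Section~\ref{sec:prelim} contains the properties of the volume and the known results that we use. Theorems~\ref{thm:bubbling}, \ref{thm:dense}, \ref{thm:rigid} and \ref{thm:stab} are proved in Sections~\ref{sec:bubbling}, \ref{sec:dense}, \ref{sec:rigid} and \ref{sec:stab} respectively.

\subsection{Notation}\label{sec:notation}
Elements of $X$ are represented by maps of zero mean unless stated otherwise, and subsequences are not relabeled.

\medskip
\noindent\begin{tabular}{@{}lp{0.76\textwidth}@{}}
$\tau_1,\dots,\tau_n$ & an orthonormal frame of $T_x\Sn$ with $\det(\tau_1,\dots,\tau_n,x)=1$\\[2pt]
$v_1\wedge\dots\wedge v_n$ & the vector product, $\langle v_1\wedge\dots\wedge v_n,v\rangle=\det(v_1,\dots,v_n,v)$\\[2pt]
$\nabla u$, $Y:Z$ & the tangential gradient and the Frobenius inner product\\[2pt]
$\id$, $P$ & the identity map of $\Sn$ and its gradient\\[2pt]
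$\fint$, $L^p$ & averages and Lebesgue spaces, by default on $\Sn$ with normalized measure\\[2pt]
$\lesssim$, $\sim$ & inequalities up to constants which depend only on $n$, except in Section~\ref{sec:bubbling}, where they may also depend on the energy bound
\end{tabular}

\section{Preliminaries}\label{sec:prelim}

\subsection{M\"obius transformations}
For $\xi\in\Sn$ let $\sigma_\xi$ be the stereographic projection from $-\xi$, and for $\lambda>0$ let $\phi_{\xi,\lambda}:=\sigma_\xi^{-1}\circ(\lambda\sigma_\xi)$. Every element of $\Mob$ has the form $\phi_{\xi,\lambda}\circ O$ with $\lambda\in(0,1]$ and $O\in\mathrm{SO}(n+1)$. A sequence tends to $\infty$ exactly when $\lambda\to0$. The group acts isometrically on $X$ by composition, preserves $\D$ and $\V$, and has two elementary properties:
\begin{align}
\phi_j\to\infty,\ v\in X\quad&\Longrightarrow\quad v\circ\phi_j\wto0\ \text{ and }\ \nabla(v\circ\phi_j)\to0\text{ in measure},\label{eq:mob1}\\
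\phi_j\to\phi,\ v_j\wto v\quad&\Longrightarrow\quad v_j\circ\phi_j\wto v\circ\phi\,.\label{eq:mob2}
\end{align}
We denote by $\mob$ its Lie algebra, which consists of the conformal vector fields of $\Sn$. We will use the invariant seminorm
\[
[u]:=\sup_{\phi\in\Mob}\fint\Big|u\circ\phi-\fint u\circ\phi\Big|\,.
\]
The Poincar\'e inequality gives $[u]\lesssim\|u\|$.

\subsection{The volume as a multilinear form}
For smooth maps $u_0,\dots,u_n$ set
\begin{equation}\label{eq:bV}
\bV(u_0,\dots,u_n):=\frac1{n!}\sum_{\pi}\fint\det\big(\partial_{\tau_1}u_{\pi(1)},\dots,\partial_{\tau_n}u_{\pi(n)},u_0\big)\,,
\end{equation}
where $\pi$ runs over the permutations of $\{1,\dots,n\}$. If $U$ is a smooth extension of $u$ to the unit ball $\mathbb B$ of $\R^{n+1}$, then by Stokes' theorem
\begin{equation}\label{eq:bulk}
\V(u)=\fint_{\mathbb B}\det\nabla U\,,\qquad \V'(u)[\psi]=(n+1)\,\bV(\psi,u,\dots,u)\,;
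\end{equation}
see \cite[Sections 2.2 and 2.4]{GLZ}. Thus $\bV$ is the polarization of $\V$, and it is \emph{symmetric in all its $n+1$ arguments}.

\begin{lemma}\label{lem:V}
The form $\bV$ extends continuously to $X^{n+1}$, and
\begin{equation}\label{eq:BMO}
|\bV(u_0,\dots,u_n)|\lesssim[u_0]\,\|u_1\|\cdots\|u_n\|\,.
\end{equation}
If $u_0$ is bounded, or if one of $u_1,\dots,u_n$ is smooth, then \eqref{eq:bV} remains valid, and so
\begin{equation}\label{eq:trivial}
|\bV(u_0,\dots,u_n)|\lesssim\int|u_0|\,|\nabla u_1|\cdots|\nabla u_n|\,.
\end{equation}
\end{lemma}

\begin{proof}
In a stereographic chart, \eqref{eq:bV} is a sum of integrals over $\R^n$ of a component of $u_0$ against a Jacobian determinant of components of $u_1,\dots,u_n$. By \cite{CLMS} these determinants have Hardy space norm $\lesssim\|u_1\|\cdots\|u_n\|$. Every ball of $\R^n$ is the image of the unit ball under a similarity, and on the unit ball the spherical and Lebesgue measures are comparable. Hence $\|u_0\|_{\mathrm{BMO}(\R^n)}\lesssim[u_0]$, and Hardy--BMO duality \cite{FS} gives \eqref{eq:BMO} for smooth maps. The other claims follow by mollification, using dominated convergence if $u_0$ is bounded and H\"older's inequality if one factor is smooth.
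\end{proof}

\subsection{The first and second variations}
Put $\A(Z):=|Z|^{n-2}Z$. We will use the standard inequalities
\begin{equation}\label{eq:alg}
\begin{aligned}
|\A(Z+Y)-\A(Z)|&\lesssim(|Z|+|Y|)^{n-2}|Y|\,,\\
(\A(Z+Y)-\A(Z)):Y&\gtrsim(|Z|+|Y|)^{n-2}|Y|^2\,,\\
|Z+Y|^n-|Z|^n-n\A(Z):Y&\gtrsim(|Z|+|Y|)^{n-2}|Y|^2\,.
\end{aligned}
\end{equation}
By Lemma~\ref{lem:V}, $\F$ is of class $C^1$ on $X$, its differential is bounded on bounded sets, and
\[
\F'(u)[\psi]=n^{-n/2}\fint\A(\nabla u):\nabla\psi-\bV(\psi,u,\dots,u)\,,\qquad \F'(u)[u]=\D(u)-\V(u)\,.
\]
A map $u\in X$ solves \eqref{eq:H} in $\Omega$ if and only if $\F'(u)$ vanishes on $X(\Omega)$. Points have zero $n$-capacity, so $X(\Sn\setminus\{\xi\})=X$.

We quote the conformal isoperimetric inequality \cite[Proposition 1.1]{GLZ} and the regularity theorem of Mou and Yang \cite[Theorem 3.6]{MY}.

\begin{theorem}\label{thm:known}
\textup{(a)} Every $u\in X$ satisfies $|\V(u)|^n\leq\D(u)^{n+1}$. If $\D(u)=\V(u)=1$, then $u$ is round.

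\textup{(b)} Every bubble is of class $C^{1,\alpha}$ for some $\alpha>0$.
\end{theorem}

In particular every bubble satisfies
\begin{equation}\label{eq:lower}
\D(\omega)=\V(\omega)=\Q(\omega)\geq1\,,
\end{equation}
with equality only if it is round.

The second variation of $\F$ at $\id$ is the quadratic form on $W^{1,2}(\Sn;\R^{n+1})$ given by
\[
L(w):=n^{-n/2}\fint\A'(P)\nabla w:\nabla w-q(w)\,,\qquad q(w):=n\,\bV(w,w,\id,\dots,\id)\,.
\]
By \eqref{eq:bV}, $q(w)$ is the integral of a bilinear expression in $w$ and $\nabla w$, so $q$ is weakly sequentially continuous on $W^{1,2}$. Let $\ell(w):=\fint\langle w,x\rangle=\frac1n\fint P:\nabla w$. We write $w\perp\mob$ if $\fint\nabla w:\nabla Z=0$ for all $Z\in\mob$; note that $\id\perp\mob$. The form $\frac{n+1}2L$ is the one called $Q_{n+1}$ in \cite[Section 2.4]{GLZ}, and \cite[Theorem 1.5]{LZ} gives the following.

\begin{theorem}[Linear stability]\label{thm:linear}
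If $\ell(w)=0$ and $w\perp\mob$, then $L(w)\gtrsim\|\nabla w\|_{L^2}^2$.
\end{theorem}

Since $\F'(s\id)=(s^{n-1}-s^n)\ell$, the bilinear form associated with $L$ satisfies $L(\id,\cdot)=-\ell$. Applying Theorem~\ref{thm:linear} to $w-\ell(w)\id$, we obtain
\begin{equation}\label{eq:coercive}
L(w)+2\ell(w)^2=L\big(w-\ell(w)\id\big)+\ell(w)^2\gtrsim\|\nabla w\|_{L^2}^2\qquad\text{for all }w\perp\mob\,.
\end{equation}

\section{Bubbling of Palais--Smale sequences}\label{sec:bubbling}

\subsection{Auxiliary results on weakly convergent sequences}
The first lemma takes the place of Wente's estimate.

\begin{lemma}\label{lem:mixed}
If $v_j\wto0$ in $X$ and $u\in X$, then
\[
\sup\big\{|\bV(v_j,u,w_2,\dots,w_n)|:\ \|w_2\|,\dots,\|w_n\|\leq1\big\}\to0\,.
\]
\end{lemma}

\begin{proof}
The form $\bV$ is bounded and smooth maps are dense, so we may assume that $u$ is smooth. By \eqref{eq:trivial} and H\"older's inequality the supremum is then $\lesssim\|\nabla u\|_{L^\infty}\|v_j\|_{L^n}$. This tends to zero by Rellich's theorem.
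\end{proof}

\begin{lemma}[Splitting]\label{lem:split}
Let $u_j\wto u$ in $X$ with $\nabla u_j\to\nabla u$ a.e., and put $v_j:=u_j-u$. Then
\[
|\nabla u_j|^n-|\nabla u|^n-|\nabla v_j|^n\to0\ \text{ in }L^1,\qquad
\F'(u_j)-\F'(u)-\F'(v_j)\to0\ \text{ in }X^*.
\]
\end{lemma}

\begin{proof}
The first claim is the Brezis--Lieb lemma \cite{BL}. The fields $R_j:=\A(\nabla u_j)-\A(\nabla u)-\A(\nabla v_j)$ tend to zero a.e., and $|R_j|\lesssim(|\nabla u|+|\nabla v_j|)^{n-2}|\nabla u|$ by \eqref{eq:alg}. By H\"older's inequality the functions $|R_j|^{n/(n-1)}$ are equi-integrable, so $R_j\to0$ in $L^{n/(n-1)}$.

For the volume term, we expand $u_j=u+v_j$ in
\[
\bV(\psi,u_j,\dots,u_j)-\bV(\psi,u,\dots,u)-\bV(\psi,v_j,\dots,v_j)\,.
\]
Every remaining term has both $u$ and $v_j$ among its arguments. By symmetry and Lemma~\ref{lem:mixed}, it tends to zero uniformly for $\|\psi\|\leq1$.
\end{proof}

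The next lemma is a local version of the subcritical compactness of \cite{HLM,SZ} and \cite[Proposition 4.1]{GLZ}. We include the truncation argument used there.

\begin{lemma}\label{lem:ae}
Let $\Sigma\subset\Sn$ be open and let $u_j\wto u$ in $X$. Assume that $\|\F'(u_j)\|_{X(\Sigma')^*}\to0$ for every open $\Sigma'\Subset\Sigma$. Then $\nabla u_j\to\nabla u$ a.e.\ in $\Sigma$ along a subsequence, and $u$ solves \eqref{eq:H} in $\Sigma$.
\end{lemma}

\begin{proof}
Fix $\delta>0$ and $\zeta\in C_c^\infty(\Sigma;[0,1])$. Put $v_j:=u_j-u$, $T(y):=\min\{1,\delta/|y|\}y$ and $E_j:=\{|v_j|>\delta\}$. Then $v_j\to0$ in $L^n$ and $\mathcal H^n(E_j)\to0$. We test $\F'(u_j)$ with $\zeta\,T\circ v_j$, which is bounded in $X$ and has modulus at most $\delta$. By \eqref{eq:trivial},
\[
\int\zeta\,\A(\nabla u_j):\nabla(T\circ v_j)\leq C\delta+o(1)\,.
\]
On $E_j$ the matrix $T'(v_j)$ is symmetric with eigenvalues in $[0,1]$. So the integrand is at least $-|\nabla u_j|^{n-1}|\nabla u|$ there, and the integral of this function over $E_j$ tends to zero. Outside $E_j$ we have $\nabla(T\circ v_j)=\nabla v_j$ a.e., and $\int_{\Sn\setminus E_j}\zeta\A(\nabla u):\nabla v_j\to0$. Hence \eqref{eq:alg} gives
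\[
\limsup_{j\to\infty}\int_{\Sn\setminus E_j}\zeta|\nabla v_j|^n\lesssim\delta\,.
\]
As $\delta$ and $\zeta$ are arbitrary, $\nabla v_j\to0$ in measure on $\Sigma$. It follows that $\A(\nabla u_j)\wto\A(\nabla u)$ in $L^{n/(n-1)}(\Sigma)$. Together with Lemma~\ref{lem:mixed}, this gives $\F'(u)[\psi]=\lim_j\F'(u_j)[\psi]=0$ for $\psi\in C_c^\infty(\Sigma;\R^{n+1})$.
\end{proof}

\subsection{Solutions on a half-space}
The following result is needed only when $\Omega\neq\Sn$. Its proof is a weak form of the Pohozaev identity for translations.

\begin{proposition}\label{prop:half}
Let $\Sigma\subset\Sn$ be an open spherical cap. If $\omega\in X$ solves \eqref{eq:H} in $\Sigma$ and $\nabla\omega=0$ a.e.\ outside $\Sigma$, then $\omega$ solves \eqref{eq:H} on $\Sn$.
\end{proposition}

\begin{proof}
We project stereographically from a point of $\partial\Sigma$, so that $\Sigma=\{x_n>0\}\subset\R^n$, and we choose the representative of $\omega$ which vanishes on $\{x_n<0\}$. Any element of $X$ which vanishes on $\{x_n<0\}$ belongs to $X(\Sigma)$.

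\smallskip
\emph{Step 1: Continuity.} Fix $x\in\R^n$, write $B_r:=B_r(x)$, and set $e(r):=\int_{B_r}|\nabla\omega|^n$. Let $\bar\omega$ be the mean of $\omega$ on $B_{4r}\setminus B_r$ if $B_{2r}\subset\Sigma$, and let $\bar\omega:=0$ otherwise. In the second case $\omega$ vanishes on a fixed proportion of the annulus, so in both cases
\[
\int_{B_{4r}\setminus B_r}|\omega-\bar\omega|^n\lesssim r^n\big(e(4r)-e(r)\big)\,.
\]
Let $\eta$ be a standard cut-off between $B_r$ and $B_{2r}$, and $\tilde\eta$ one between $B_{2r}$ and $B_{4r}$. The maps $\psi:=\eta(\omega-\bar\omega)\in X(\Sigma)$ and $\tilde\omega:=\tilde\eta(\omega-\bar\omega)$ have norm $\lesssim e(4r)^{1/n}$, and $\bV(\psi,\omega,\dots,\omega)=\bV(\psi,\tilde\omega,\dots,\tilde\omega)$. Thus $\F'(\omega)[\psi]=0$ and \eqref{eq:BMO} yield
\[
e(r)\leq C\big(e(4r)-e(r)\big)+Ce(4r)^{1+1/n}\,.
\]
Hence $e(r)\leq\vartheta e(4r)$ for some $\vartheta<1$ and all small $r$, uniformly in $x$. By Morrey's lemma $\omega$ is continuous on $\R^n$. Changing the center of the projection, we see that it is continuous on $\Sn$.

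\smallskip
\emph{Step 2: Translations.} For $h>0$ put
\[
\omega_h:=\omega(\cdot-he_n),\quad v:=\omega_h-\omega,\quad \mu:=|\nabla\omega|+|\nabla\omega_h|,\quad
K_h:=\int_{\R^n}\mu^{n-2}|\nabla v|^2\,.
\]
Then $v\in X(\Sigma)$ and $\|v\|_{L^n(\R^n)}\lesssim h$, and $\|v\|_{L^\infty}\to0$ as $h\to0$ by Step 1. We have $\F(\omega_h)-\F(\omega)-\F'(\omega)[v]=0$. By \eqref{eq:alg} and Taylor's formula for $\V$, this gives
\[
K_h\lesssim\sup_{s\in[0,1]}|\bV(v,v,\omega+sv,\dots,\omega+sv)|\,.
\]
Given $\varepsilon>0$, choose $\gamma\in C^\infty(\Sn;\R^{n+1})$ with $\|\omega-\gamma\|_{L^\infty}<\varepsilon$, and write one of the arguments $\omega+sv$ as $(\omega+sv-\gamma)+\gamma$. We apply \eqref{eq:trivial} with $u_0=\omega+sv-\gamma$ to the first resulting term and with $u_0=v$ to the second. For small $h$ we get
\[
K_h\lesssim\varepsilon K_h+\|\nabla\gamma\|_{L^\infty(\R^n)}\int_{\R^n}|v|\,|\nabla v|\,\mu^{n-2}
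\lesssim\varepsilon K_h+\|\nabla\gamma\|_{L^\infty(\R^n)}\,h\,K_h^{1/2}\,.
\]
Fixing $\varepsilon$ small, we conclude that $K_h=O(h^2)$.

\smallskip
\emph{Step 3: Conclusion.} On the strip $S_h:=\{0<x_n<h\}$ we have $\nabla\omega_h=0$, so $\int_{S_h}|\nabla\omega|^n\leq K_h=O(h^2)$. Let $\psi\in C_c^\infty(\R^n;\R^{n+1})$ and $\chi_h:=\min\{x_n^+/h,1\}$. Since $\chi_h\psi\in X(\Sigma)$,
\[
|\F'(\omega)[\psi]|=|\F'(\omega)[(1-\chi_h)\psi]|\leq C_\psi\int_{S_h\cap\operatorname{supp}\psi}\Big(|\nabla\omega|^n+\frac{|\nabla\omega|^{n-1}}h\Big)=O\big(h^{\frac{n-1}n}\big)\,.
\]
We let $h\to0$ and recall that such maps $\psi$ are dense in $X$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:bubbling}}

\begin{proof}
\emph{Step 1: Removing the weak limit.} We may assume that $u_j\wto u$. By Lemma~\ref{lem:ae} and the assumption on $\Sn\setminus\Omega$, the map $u$ solves \eqref{eq:H} in $\Omega$ and $\nabla u_j\to\nabla u$ a.e.\ on $\Sn$. By Lemma~\ref{lem:split}, the sequence $v_j:=u_j-u$ satisfies
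\begin{equation}\label{eq:P}
v_j\wto0\,,\qquad\|\nabla v_j\|_{L^n(\Sn\setminus\Omega)}\to0\,,\qquad\|\F'(v_j)\|_{X(\Omega)^*}\to0\,.
\end{equation}

\emph{Step 2: Removing one bubble.} Let $(v_j)$ be any sequence satisfying \eqref{eq:P} and $\inf_j\|v_j\|>0$. By Rellich's theorem $v_j\to0$ in $W^{1,n}(\Sn\setminus\overline\Omega)$, so the extension theorem shows that the distance from $v_j$ to $X(\Omega)$ tends to zero. Therefore $\D(v_j)-\V(v_j)=\F'(v_j)[v_j]\to0$, and \eqref{eq:BMO} gives $\liminf_j[v_j]>0$. By Rellich's theorem again, there are $\phi_j=\phi_{\xi_j,\lambda_j}$ such that
\[
\tilde v_j:=v_j\circ\phi_j\wto\omega\neq0\qquad\text{in }X\,.
\]
By \eqref{eq:mob2} we have $\lambda_j\to0$, and we may assume that $\xi_j\to\xi$.

In the chart $\sigma_{\xi_j}$, the set $\Omega_j:=\phi_j^{-1}(\Omega)$ is $\lambda_j^{-1}\sigma_{\xi_j}(\Omega)$. As $\partial\Omega$ is smooth, a subsequence of these sets converges to $\R^n$, to a half-space or to the empty set. In other words, there is a set $\Sigma$, equal to $\Sn\setminus\{-\xi\}$, to an open cap or to $\emptyset$, such that $\mathbf 1_{\Omega_j}\to\mathbf 1_\Sigma$ a.e.\ and each compact subset of $\Sigma$ lies in $\Omega_j$ for large $j$.

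By Lemma~\ref{lem:ae}, $\omega$ solves \eqref{eq:H} in $\Sigma$ and $\nabla\tilde v_j\to\nabla\omega$ a.e.\ there. Outside $\Sigma$ we have $\nabla\tilde v_j\to0$ in measure by \eqref{eq:P}, and so $\nabla\omega=0$. Thus $\Sigma\neq\emptyset$, and $\omega$ is a bubble; if $\Sigma$ is a cap, this is Proposition~\ref{prop:half}. Moreover $\nabla\tilde v_j\to\nabla\omega$ a.e.\ on $\Sn$ along a subsequence.

Put $v_j':=v_j-\omega\circ\phi_j^{-1}$. Lemma~\ref{lem:split} for $(\tilde v_j)$ and conformal invariance give
\begin{equation}\label{eq:step}
|\nabla v_j|^n-|\nabla v_j'|^n-|\nabla(\omega\circ\phi_j^{-1})|^n\to0\ \text{ in }L^1,\qquad \F'(v_j)-\F'(v_j')\to0\ \text{ in }X^*.
\end{equation}
In addition $v_j'\wto0$ by \eqref{eq:mob1}, and $\int_{\Sn\setminus\Omega_j}|\nabla\omega|^n\to0$ by dominated convergence. Hence $(v_j')$ satisfies \eqref{eq:P} again, and $\D(v_j')\leq\D(v_j)-1+o(1)$ by \eqref{eq:lower}.

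\smallskip
\emph{Step 3: Iteration.} We repeat Step 2 as long as the remainder does not tend to zero. Each repetition lowers the energy by at least one, so the process stops. This gives the decomposition, and summing \eqref{eq:step} we find
\[
|\nabla u_j|^n-|\nabla u|^n-\sum_{i=1}^N|\nabla(\omega_i\circ\phi_{i,j}^{-1})|^n\to0\quad\text{in }L^1\,.
\]
The energy identity and the convergence of the measures follow.

Finally, let $v_j^l$ be the remainder after $l$ repetitions, so that $v_j^l\circ\phi_{l,j}\wto0$. Assume by induction that $v_j^l\circ\phi_{i,j}\wto0$ for all $i\leq l$. Since $v_j^l\circ\phi_{l+1,j}\wto\omega_{l+1}\neq0$, \eqref{eq:mob2} shows that $\phi_{i,j}^{-1}\circ\phi_{l+1,j}\to\infty$ for $i\leq l$. Then \eqref{eq:mob1} gives the induction hypothesis for $l+1$.
\end{proof}

\section{Non-conformal bubbles}\label{sec:dense}

\subsection{The symmetry classes}
Write the points of $\Sn\subset\C\times\C\times\R^{n-3}$ as $(z_1,z_2,y)$, with $z_1=r_1e^{i\theta_1}$ and $z_2=r_2e^{i\theta_2}$, and put
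\[
t:=r_2/r_1\,.
\]
Let $G\subset\mathrm{SO}(n+1)$ be the compact group generated by
\[
g_{\alpha,\beta}(z_1,z_2,y):=(e^{i\alpha}z_1,e^{i\beta}z_2,y)\qquad\text{and}\qquad\kappa(z_1,z_2,y):=(\bar z_1,\bar z_2,y)\,.
\]
For integers $k,m\geq1$, define a homomorphism $\varrho\colon G\to G$ by $\varrho(g_{\alpha,\beta}):=g_{k\alpha,m\alpha+\beta}$ and $\varrho(\kappa):=\kappa$. The action $u\mapsto\varrho(g)\circ u\circ g^{-1}$ on $X$ is isometric and preserves $\F$. Its space of fixed points $X_{k,m}$ consists of the maps in $X$ of the form
\begin{equation}\label{eq:ansatz}
u=\big(a\,e^{ik\theta_1},\ b\,e^{i(m\theta_1+\theta_2)},\ f\big)\,,
\end{equation}
where the \emph{profile} $(a,b,f)\colon\Sn\to\R\times\R\times\R^{n-3}$ is independent of $\theta_1$ and $\theta_2$. For $n=3$ the component $f$ is absent. Averaging test functions over $G$, as in \cite{Palais}, we get
\begin{equation}\label{eq:palais}
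\|\F'(u)\|_{X^*}=\|\F'(u)\|_{X_{k,m}^*}\qquad\text{for }u\in X_{k,m}\,.
\end{equation}
A direct computation gives
\begin{equation}\label{eq:density}
|\nabla u|^2=|\nabla a|^2+|\nabla b|^2+|\nabla f|^2+\frac{k^2a^2+m^2b^2}{r_1^2}+\frac{b^2}{r_2^2}\,.
\end{equation}
The set $\{z_1z_2=0\}$ has codimension two, so it is removable for Sobolev functions. Hence the profile of an element of $X_{k,m}$ also defines an element of $X_{k',m'}$, for all $k',m'\geq1$.

We will use hyperbolic coordinates. The map $(z_1,z_2,y)\mapsto\big(\theta_1,(1,z_2,y)/r_1\big)$ is an isometry from $\{z_1\neq0\}$, with the metric $r_1^{-2}g_{\Sn}$, onto $\mathbb S^1\times\Hy$, where $\Hy$ is the hyperboloid model. We take $p:=(z_2,y)/r_1\in\R^{n-1}$ as a global chart of $\Hy$. The following bound is in the spirit of Strauss' radial lemma \cite{Strauss}.

\begin{lemma}\label{lem:a}
If $u\in X_{k,m}$, then $a$ is continuous on $\{z_1\neq0\}$, and
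\begin{equation}\label{eq:a}
|a|^n\lesssim\frac{\D(u)}{k\,(1+kt)}\,.
\end{equation}
If $u_j\wto u$ in $X_{k,m}$, then $a_j\to a$ locally uniformly on $\{z_1\neq0\}$.
\end{lemma}

\begin{proof}
By \eqref{eq:density} and conformal invariance, $\int_{\Hy}(|\nabla a|^n+k^n|a|^n)\lesssim\D(u)$, with the hyperbolic gradient and measure. The exponent $n$ exceeds the dimension of $\Hy$. Morrey's embedding therefore gives the continuity, the last claim, and the bound
\[
|a(p)|^n\lesssim\frac1k\int_{B_{1/k}(p)}\big(|\nabla a|^n+k^n|a|^n\big)
\]
on hyperbolic balls. Both sides are invariant under rotations of $z_2$. If $p'$ is obtained from $p$ by such a rotation, their hyperbolic distance $d$ satisfies $2\sinh(d/2)=|p-p'|$. So the two balls are disjoint when $|p-p'|\geq3/k$. The orbit of $p$ is a Euclidean circle of radius $t$, and thus contains $\gtrsim1+kt$ centers of pairwise disjoint balls. Summing over these balls proves \eqref{eq:a}.
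\end{proof}

We need two expressions for the volume. By \eqref{eq:bulk}, $\V(u)=|\mathbb B|^{-1}\int_{\Sn}u^*\alpha$ for smooth $u$ and any primitive $\alpha$ of the volume form of $\R^{n+1}$. We choose the primitives obtained by replacing the area form of the first, or the second, complex plane with $\frac12r^2\dd\theta$. With $\gamma:=(2|\mathbb B|)^{-1}$ and $\dd f:=\dd f^1\wedge\dots\wedge\dd f^{n-3}$, this gives
\begin{align}
\V(u)&=\gamma k\int_{\Sn}a^2b\ \dd\theta_1\wedge\dd b\wedge\dd\theta_2\wedge\dd f\,,\label{eq:V1}\\
\V(u)&=\gamma k\int_{\Sn}ab^2\ \dd a\wedge\dd\theta_1\wedge\dd\theta_2\wedge\dd f\,.\label{eq:V2}
\end{align}
By mollification, \eqref{eq:V1} holds for all $u\in X_{k,m}$, since $a$ is bounded, and \eqref{eq:V2} holds if $b$ is bounded. For a fixed profile, the volume is proportional to $k$ and \emph{independent of $m$}. From \eqref{eq:V1} and \eqref{eq:density} we also get
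\begin{equation}\label{eq:Va}
|\V(u)|\lesssim\fint|a|\,\frac{k|a|}{r_1}\,|\nabla b|\,\frac{|b|}{r_2}\,|\nabla f|^{n-3}\lesssim\|a\|_{L^\infty}\D(u)\,.
\end{equation}

\subsection{Existence of minimizers}
Define
\[
E(k,m):=\inf\{\Q(u):u\in X_{k,m},\ \V(u)>0\}\,.
\]

\begin{proposition}\label{prop:exist}
For all $k,m\geq1$ the infimum is attained by a bubble of energy $E(k,m)$, and this bubble is not weakly conformal. If $m\leq k$, then $E(k,m)\sim k$.
\end{proposition}

\begin{proof}
\emph{Step 1: Size of the infimum.} By \eqref{eq:a} and \eqref{eq:Va} we have $|\V|^n\lesssim k^{-1}\D^{n+1}$ on $X_{k,m}$, so $E(k,m)\gtrsim k$. For the upper bound, fix $\eta_1,\eta_2\in C_c^\infty([0,1))$ with $\eta_1=1$ near $0$ and $\eta_2=1$ near $\operatorname{supp}\eta_1$. Define a profile by
\[
a:=\eta_1(k|p|)\,,\qquad(b\,e^{i\theta_2},f):=\eta_2(k|p|)\,kp\,.
\]
Formula \eqref{eq:V1} also holds for $\id$, which has the form \eqref{eq:ansatz} with $(k,m)=(1,0)$. As $\V(\id)>0$, the coordinates $(\theta_1,p)$ are positively oriented. Hence our profile has volume $2\pi\gamma k\int_{\R^{n-1}}\eta_1(|p|)^2\,\dd p\sim k$, and $E(k,m)$ is finite. If $m\leq k$, the gradient of the map on $\mathbb S^1\times\Hy$ is $\lesssim k$ and is supported in a set of measure $\lesssim k^{1-n}$. Thus its energy is $\lesssim k$, and $E(k,m)\lesssim k$.

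\smallskip
\emph{Step 2: A Palais--Smale sequence.} Write $E:=E(k,m)$ and take a minimizing sequence scaled so that $\V=E$; then $\D\to E$. The $C^1$ functional $\mathcal G:=\D^{(n+1)/n}-E^{1/n}\V$ is nonnegative on $X_{k,m}$ and tends to zero along this sequence. Ekeland's principle \cite{Ekeland} yields $u_j\in X_{k,m}$ with
\[
\D(u_j)\to E\,,\qquad\V(u_j)\to E\,,\qquad\|\mathcal G'(u_j)\|_{X_{k,m}^*}\to0\,.
\]
Since $\mathcal G'(u_j)=(n+1)E^{1/n}\F'(u_j)+o(1)$, \eqref{eq:palais} shows that $\F'(u_j)\to0$ in $X^*$.

\smallskip
\emph{Step 3: A non-constant limit.} By \eqref{eq:Va} there are points $x_j\in\{z_1\neq0\}$ with $\liminf_j|a_j(x_j)|>0$, and by \eqref{eq:a} the numbers $t(x_j)$ are bounded. If $n\geq4$, the maps $\phi_{\xi,\lambda}$ with $\xi\in\{z_1=z_2=0\}$ commute with $G$ and preserve $\theta_1$, $\theta_2$ and $t$. Any point $(z,y)$ with $z=(z_1,z_2)\neq0$ is the image of $(z/|z|,0)$ under one of them. After composing $u_j$ with such maps, we may assume in all dimensions that $x_j\in\{y=0\}$. Then $r_1(x_j)=(1+t(x_j)^2)^{-1/2}$ stays away from zero.

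Let $u\in X_{k,m}$ be the weak limit of a subsequence. By Lemma~\ref{lem:a} we have $a\not\equiv0$, and by Lemma~\ref{lem:ae} the map $u$ is a bubble. By \eqref{eq:lower} and lower semicontinuity, $E\leq\Q(u)=\D(u)\leq E$.

Finally, the fields $\partial_{\theta_1}$ and $\partial_{\theta_2}$ are orthogonal on $\Sn$, whereas $\langle\partial_{\theta_1}u,\partial_{\theta_2}u\rangle=mb^2$. Since $\V(u)\neq0$ we have $b\not\equiv0$, so $u$ is not weakly conformal.
\end{proof}

\subsection{The cost of a twist}
By \eqref{eq:density}, the dependence of the energy on $m$ is governed by
\[
I(u):=\fint|\nabla u|^{n-2}\,\frac{b^2}{r_1^2}\,.
\]
For a minimizer the energy bound alone gives $I(u)\lesssim k/m^2$. The equation gives much more.

\begin{proposition}\label{prop:twist}
Let $1\leq m\leq k$, and let $u\in X_{k,m}$ be a bubble of energy $E(k,m)$. Then
\[
\frac1k\lesssim I(u)\lesssim\frac1{\sqrt{km}}\,.
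\]
\end{proposition}

\begin{proof}
We have $\D(u)=\V(u)\sim k$, so \eqref{eq:a} becomes
\begin{equation}\label{eq:asmall}
|a|^n\lesssim\frac1{1+kt}\,.
\end{equation}

\emph{Step 1: The lower bound.} The map $u$ is bounded by Theorem~\ref{thm:known}(b). From \eqref{eq:V2}, \eqref{eq:asmall} and the Cauchy--Schwarz inequality,
\[
k\lesssim\V(u)\lesssim k\fint\frac{|b|}{r_1}\,\frac{|b|}{r_2}\,|\nabla a|\,|\nabla f|^{n-3}\leq k\fint\frac{|b|}{r_1}|\nabla u|^{n-1}\lesssim k\,I(u)^{1/2}\,k^{1/2}\,.
\]

\emph{Step 2: A weighted estimate.} Put
\[
w:=|\nabla u|^{n-2}\,,\qquad e_b:=|\nabla b|^2+\frac{b^2}{r_2^2}+\frac{m^2b^2}{r_1^2}\,,\qquad
h:=\Big(\max\big\{1,\,k\min\{t,\tfrac12\}\big\}\Big)^{3/2}.
\]
We claim that
\begin{equation}\label{eq:agmon}
\fint h\,w\,e_b\lesssim k\,.
\end{equation}
We have $|\nabla\log t|^2=r_1^{-2}+r_2^{-2}=(1+t^2)/r_2^2$, and $h$ is constant on $\{t\geq\frac12\}$. Therefore
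\begin{equation}\label{eq:gradh}
|\nabla h|\leq\frac32\cdot\frac{\sqrt5}2\cdot\frac h{r_2}\leq\frac74\,\frac h{r_2}\,.
\end{equation}
Since $h$ is bounded and $b/r_2\in L^n$, the map $\psi$ with profile $(0,hb,0)$ belongs to $X_{k,m}$. We use it as a test function. On the one hand, by \eqref{eq:gradh},
\[
\nabla u:\nabla\psi=h\,e_b+b\,\langle\nabla h,\nabla b\rangle\geq h\,e_b-\frac74\,h\,\frac{|b|}{r_2}|\nabla b|\geq\frac18\,h\,e_b\,.
\]
On the other hand, differentiating \eqref{eq:V1} along $u+s\psi$ gives
\[
\V'(u)[\psi]=\gamma k\int_{\Sn}a^2\,\dd\theta_1\wedge\dd(hb^2)\wedge\dd\theta_2\wedge\dd f\,.
\]
Here $|\nabla(hb^2)|/r_2\lesssim h\,e_b$ by \eqref{eq:gradh}, and $(k|a|/r_1)|\nabla f|^{n-3}\leq w$ by \eqref{eq:density}. Thus $\F'(u)[\psi]=0$ implies
\[
\fint h\,w\,e_b\leq C_1\fint|a|\,h\,w\,e_b
\]
with $C_1=C_1(n)$, and both integrals are finite. By \eqref{eq:asmall} there is $R=R(n)$ such that $C_1|a|\leq\frac12$ on $\{kt\geq R\}$. This part of the right-hand side can be absorbed into the left. On $\{kt<R\}$ we have $|a|h\lesssim1$, and $\fint w\,e_b\lesssim\D(u)\lesssim k$. This proves \eqref{eq:agmon}.

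\smallskip
\emph{Step 3: The upper bound.} Let $s:=\min\{t,1/m\}$. The last two terms of $e_b$ show that $b^2/r_1^2\leq s^2e_b$. Since $s\leq1/m$ and $s\leq2\min\{t,\frac12\}$,
\[
s^2=s^{1/2}s^{3/2}\leq m^{-1/2}(2/k)^{3/2}\,h\,.
\]
Hence $I(u)\lesssim m^{-1/2}k^{-3/2}\fint h\,w\,e_b\lesssim(km)^{-1/2}$.
\end{proof}

\subsection{The proof of Theorem \ref{thm:dense}}

\begin{proof}
Let $1\leq m\leq k$, and let $u\in X_{k,m}$ be the bubble from Proposition~\ref{prop:exist}, so that $\D(u)=\V(u)=E(k,m)$. We use its profile to build a competitor $\tilde u$ in three other classes.

In $X_{k+1,m}$ we have $|\nabla\tilde u|\leq(1+\frac1k)|\nabla u|$ and $\V(\tilde u)\geq\V(u)$. For $m=1$ this gives
\begin{equation}\label{eq:stepk}
E(k+1,1)\leq\big(1+\tfrac1k\big)^{n(n+1)}E(k,1)\leq E(k,1)+C_0\,.
\end{equation}

In $X_{k,m+1}$ the volume is unchanged and $|\nabla\tilde u|^2=|\nabla u|^2+(2m+1)b^2/r_1^2\leq4|\nabla u|^2$. So $0\leq\D(\tilde u)-\D(u)\lesssim mI(u)\lesssim(m/k)^{1/2}$ by Proposition~\ref{prop:twist}. Since $\D(u)\geq1$,
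\begin{equation}\label{eq:stepm}
E(k,m+1)\leq\frac{\D(\tilde u)^{n+1}}{\D(u)^n}\leq E(k,m)+C\Big(\frac mk\Big)^{1/2}.
\end{equation}

In $X_{k,1}$ the volume is again unchanged, and $|\nabla u|^n-|\nabla\tilde u|^n\geq(m^2-1)|\nabla u|^{n-2}b^2/r_1^2$. By Proposition~\ref{prop:twist},
\begin{equation}\label{eq:gain}
E(k,1)\leq\frac{\D(\tilde u)^{n+1}}{\D(u)^n}\leq\D(\tilde u)\leq E(k,m)-c_0\,\frac{m^2-1}k\,.
\end{equation}
The constants $C_0,C,c_0>0$ depend only on $n$.

It suffices to treat large $E$, since the remaining values are then covered by increasing $C_n$. Let $k$ be the largest integer with $E(k,1)\leq E$. By \eqref{eq:stepk} we have $E<E(k,1)+C_0$, so $k\sim E$. Let $m_0$ be the least positive integer with $c_0(m_0^2-1)\geq C_0k$. Then $m_0\lesssim\sqrt k$, and $m_0\leq k$ because $E$ is large. By \eqref{eq:gain},
\[
E(k,1)\leq E<E(k,m_0)\,.
\]
So there is $m<m_0$ with $E(k,m)\leq E<E(k,m+1)$, and \eqref{eq:stepm} gives
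\[
0<E(k,m+1)-E\lesssim(m_0/k)^{1/2}\lesssim E^{-1/4}\,.
\]
By Proposition~\ref{prop:exist}, $E(k,m+1)$ is the energy of a bubble which is not weakly conformal.
\end{proof}

\section{Rigidity of round bubbles}\label{sec:rigid}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Round bubbles minimize $\Q$ by Theorem~\ref{thm:known}(a), so (i) implies (iii). Steps 1 and 2 show that (iii) implies (ii), and Step 3 shows that (ii) implies (i). Recall that $\omega\in C^{1,\alpha}$, and write $e(u):=(|\nabla u|^2/n)^{n/2}$.

\smallskip
\emph{Step 1: A local minimizer takes values in a sphere.} Translate $\omega$ so that $\fint e(\omega)\,\omega=0$, and let $U$ be a $C^1$ extension of $\omega$ to $\overline{\mathbb B}$. For small $p\in\R^{n+1}$ consider
\[
\Phi_p(y):=\lambda_p(y)\,(y-|y|^2p)\,,\qquad\lambda_p(y):=\big(1-2\langle p,y\rangle+|p|^2|y|^2\big)^{-1}.
\]
This is a M\"obius map of $\R^{n+1}$ with conformal factor $\lambda_p$. Hence
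\[
\D(\Phi_p\circ\omega)=\fint\lambda_p(\omega)^ne(\omega)\,,\qquad\V(\Phi_p\circ\omega)=\fint_{\mathbb B}\lambda_p(U)^{n+1}\det\nabla U\,.
\]
At $p=0$ the first function has zero gradient by our normalization, and so does the second because $\F'(\omega)=0$. Moreover $\Delta_p\lambda_p^s|_{p=0}=2s(2s+1-n)|y|^2$, where $\Delta_p$ is the Laplacian in $p$. With $M_1:=\fint|\omega|^2e(\omega)$ and $M_2:=\fint_{\mathbb B}|U|^2\det\nabla U$, local minimality gives
\[
0\leq\Delta_p\log\Q(\Phi_p\circ\omega)\big|_{p=0}=\frac{2n(n+1)}{\D(\omega)}\big((n+1)M_1-(n+3)M_2\big)\,.
\]
On the other hand, testing \eqref{eq:H} with $|\omega|^2\omega$ and using $\dv(|y|^2y)=(n+3)|y|^2$, we find
\[
M_1+\frac{n^{-n/2}}2\fint|\nabla\omega|^{n-2}\big|\nabla|\omega|^2\big|^2=\fint|\omega|^2\langle\omega,J(\omega)\rangle=\frac{n+3}{n+1}M_2\,.
\]
Therefore $|\omega|$ is equal to a constant $R>0$.

\smallskip
\emph{Step 2: A local minimizer is conformal.} The normal component of \eqref{eq:H} now reads $e(\omega)=\langle\omega,J(\omega)\rangle$. Let $\Phi$ be a M\"obius transformation of $S:=\{|y|=R\}$ close to the identity, with conformal factor $\lambda$. Passing from $\omega$ to $\Phi\circ\omega$ multiplies both sides of this identity by $\lambda(\omega)^n$. The volume of an $S$-valued map is $R^{n+1}$ times its degree, so
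\[
\D(\Phi\circ\omega)=\V(\Phi\circ\omega)=\V(\omega)=\D(\omega)\,.
\]
Thus $\Phi\circ\omega$ is also a local minimizer of $\Q$, and hence a critical point of $\D$ among $S$-valued maps. Equivalently, $\omega$ is critical for $u\mapsto\int\lambda(u)^n|\nabla u|^n$ among such maps. For every $C^1$ field $\psi$ tangent to $S$ along $\omega$, this means
\[
\int\lambda(\omega)^n\A(\nabla\omega):\nabla\psi+\lambda(\omega)^{n-1}|\nabla\omega|^n\langle\nabla\lambda(\omega),\psi\rangle=0\,.
\]
Subtracting \eqref{eq:H} tested with $\lambda(\omega)^n\psi$, we obtain
\[
|\nabla\omega|^{n-2}\big(n\nabla\omega\,\nabla\omega^t-|\nabla\omega|^2I\big)\nabla\lambda(\omega)=0\quad\text{on }\Sn\,.
\]
As $\Phi$ varies, the vectors $\nabla\lambda(y)$ span $T_yS$ for each $y\in S$. So $\omega$ is weakly conformal.

\smallskip
\emph{Step 3: A conformal bubble is round.} On the open set $\{\nabla\omega\neq0\}$ the system is elliptic with analytic coefficients, so $\omega$ is real analytic there \cite[Chapter 6]{Morrey}. On this set it is a conformal immersion, and \eqref{eq:H} says that its principal curvatures add up to $n$.

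At each point, such a hypersurface has a principal curvature $\kappa$ of multiplicity at least $n-1$. For $n\geq4$ this holds for all conformally flat hypersurfaces \cite{Cartan}. For $n=3$ it follows from \cite[Theorem 1]{dRT}, which states that no conformally flat hypersurface of $\R^4$ has three distinct principal curvatures and nonzero constant mean curvature; this Euclidean case is attributed there to Defever. So on some connected open set one of the following cases occurs.
\begin{itemize}
\item $\kappa\equiv1$. The hypersurface is part of a unit sphere.
\item $\kappa\equiv0$. The principal curvatures are constant, and the hypersurface is part of a cylinder $\mathbb S^1(1/n)\times\R^{n-1}$. This is the image of an isometric immersion of $\R^n$.
\item $\kappa\notin\{0,1\}$. The remaining curvature is a function of $\kappa$ and differs from $\kappa$, so the hypersurface is rotational \cite[Theorem 4.2]{dCD}. Let $\rho$ be the distance to the axis and $\vartheta$ the angle of the profile curve with the axis. The profile equation has the first integral $\rho^{n-1}\cos\vartheta-\rho^n=\rho^n(\kappa-1)\neq0$. Hence the profile extends to a complete curve on which $\rho$ lies between two positive constants. The extended hypersurface has infinite area and is conformal to $\R\times\mathbb S^{n-1}$.
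\end{itemize}
By Liouville's theorem, a conformal map between connected open subsets of $\Sn$ is the restriction of a M\"obius map. Thus $\omega$ agrees on an open set with an analytic conformal immersion $W\colon\Sn\setminus Z\to\R^{n+1}$ of one of these three models, where $Z$ has zero, one or two points respectively.

The interior of $\{\omega=W\}$ is closed in the connected set $\Sn\setminus Z$. Indeed, at a limit point we have $\nabla\omega=\nabla W\neq0$, so both maps are analytic nearby. Hence $\omega=W$ on $\Sn\setminus Z$. The last two models have infinite energy, so $\omega$ is a translate of a M\"obius transformation. It preserves orientation because $\V(\omega)>0$.
\end{proof}

\section{Quantitative stability}\label{sec:stab}

\subsection{Reduction to a local estimate}
Theorem~\ref{thm:stab} follows from Theorem~\ref{thm:bubbling} and the next proposition.

\begin{proposition}\label{prop:local}
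There is $\delta_n>0$ such that \eqref{eq:stab} holds whenever $\|u-\id\|\leq\delta_n$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:stab}]
If the theorem fails, there are maps $u_j$ with
\[
\tfrac12\leq\D(u_j)\leq1+\tfrac1j\qquad\text{and}\qquad\inf_{\phi\in\Mob}\|u_j-\phi\|^{n-1}>j\,\|\F'(u_j)\|_{X^*}\,.
\]
They form a Palais--Smale sequence on $\Sn$. By \eqref{eq:lower}, exactly one of the maps $u,\omega_1,\dots,\omega_N$ in Theorem~\ref{thm:bubbling} is non-constant, and it has energy one. So it is round, and $u_j\circ\phi_j\to\id$ in $X$ for suitable $\phi_j\in\Mob$. Both sides of \eqref{eq:stab} are conformally invariant, so this contradicts Proposition~\ref{prop:local}.
\end{proof}

\subsection{Proof of the local estimate}

\begin{proof}[Proof of Proposition \ref{prop:local}]
\emph{Step 1: Choice of the M\"obius map.} Let $(Z_i)$ be a basis of $\mob$, and set
\[
\Psi_i(\phi,u):=\fint\nabla(u\circ\phi):\nabla Z_i=-\fint\langle u\circ\phi,\Delta Z_i\rangle\,.
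\]
A change of variables shows that $\Psi$ is smooth on $\Mob\times X$. It vanishes at $(\id,\id)$, where its derivative in $\phi$ is the invertible Gram matrix of the $\nabla Z_i$. By the implicit function theorem and conformal invariance, we may assume that $u=\id+w$ with $w\perp\mob$ and $\|w\|$ small.

Define $N(w)\geq0$ by $N(w)^2:=\|\nabla w\|_{L^2}^2+\|w\|^n$. It is enough to prove that
\begin{equation}\label{eq:goal}
\F'(\id+w)\big[w-2\ell(w)\id\big]\gtrsim N(w)^2
\end{equation}
for such $w$. Indeed, this gives $\|w\|^n\lesssim\|\F'(u)\|_{X^*}\|w\|$.

\smallskip
\emph{Step 2: Expansion.} Write $N=N(w)$. As $\F'(\id)=0$, we have $\F'(\id+w)[w]=M(w)-q(w)-R(w)$, where
\[
M(w):=n^{-n/2}\fint\big(\A(P+\nabla w)-\A(P)\big):\nabla w
\]
and $R(w)$ is a linear combination of values of $\bV$ on $i+1$ copies of $w$ and $n-i$ copies of $\id$, with $2\leq i\leq n$. The term with $i=n$ is $\lesssim\|w\|^{n+1}\leq N^{2+2/n}$. We estimate the others as in \cite[Section 5.2]{GLZ}. For $2\leq i\leq n-1$ the exponent $\beta:=\frac{2ni}{2n-1}$ lies in $[2,n]$, and $\|w\|_{L^{2n}}\lesssim\|w\|\leq N^{2/n}$. By \eqref{eq:trivial}, the corresponding term is
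\[
\lesssim\fint|w|\,|\nabla w|^i\leq\|w\|_{L^{2n}}\Big(\fint|\nabla w|^\beta\Big)^{\frac{2n-1}{2n}}\lesssim N^{2+1/n}\,.
\]
Next, a pointwise Taylor expansion gives $\F'(\id+w)[\id]=L(\id,w)+O(N^2)=-\ell(w)+O(N^2)$. Since $|\ell(w)|\lesssim N$, the left-hand side of \eqref{eq:goal} equals
\[
M(w)-q(w)+2\ell(w)^2+O(N^{2+1/n})\,.
\]

\emph{Step 3: Compactness.} Suppose that \eqref{eq:goal} fails. Then there are nonzero $w_j\perp\mob$ with $\|w_j\|\to0$ such that, with $N_j:=N(w_j)$ and $\hat w_j:=w_j/N_j$,
\[
\limsup_{j\to\infty}\Big(\frac{M(w_j)}{N_j^2}-q(\hat w_j)+2\ell(\hat w_j)^2\Big)\leq0\,.
\]
We may assume that $\nabla w_j\to0$ a.e.\ and $\hat w_j\wto\hat w$ in $W^{1,2}$. Then $\hat w\perp\mob$, and
\begin{equation}\label{eq:limit}
\limsup_{j\to\infty}\frac{M(w_j)}{N_j^2}\leq q(\hat w)-2\ell(\hat w)^2\,.
\end{equation}
We have $M(w_j)/N_j^2=n^{-n/2}\fint B_j\nabla\hat w_j:\nabla\hat w_j$, where the forms $B_j:=\int_0^1\A'(P+s\nabla w_j)\,\dd s$ are nonnegative and converge a.e.\ to $\A'(P)$. By Egorov's theorem and weak lower semicontinuity, the left-hand side of \eqref{eq:limit} is at least $n^{-n/2}\fint\A'(P)\nabla\hat w:\nabla\hat w$. Thus $L(\hat w)+2\ell(\hat w)^2\leq0$, and $\hat w=0$ by \eqref{eq:coercive}. But $M(w_j)\gtrsim N_j^2$ by \eqref{eq:alg}, which now contradicts \eqref{eq:limit}.
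\end{proof}

\begin{remark}[Optimality]\label{rmk:opt}
Fix $v\in X$ with small norm, let $\phi_j\to\infty$, and put $u_j:=\id+v\circ\phi_j$. By \eqref{eq:mob1} and Lemma~\ref{lem:split},
\[
\D(u_j)\to1+\D(v)\qquad\text{and}\qquad\|\F'(u_j)\|_{X^*}\to\|\F'(v)\|_{X^*}\lesssim\|v\|^{n-1}.
\]
On the other hand, $\liminf_j\|u_j-\psi_j\|\geq\|v\|$ for any $\psi_j\in\Mob$. This follows from Lemma~\ref{lem:split} if $(\psi_j)$ converges, and from $u_j-\psi_j\wto\id$ if $\psi_j\to\infty$. Hence the exponent $n-1$ in \eqref{eq:stab} cannot be lowered.
\end{remark}

\begin{remark}[Almost minimizers]\label{rmk:GLZ}
Let $\V(u)=1$ and suppose that the deficit $\delta:=\D(u)^{(n+1)/n}-1$ is small and positive. Ekeland's principle for $\mathcal G:=\D^{(n+1)/n}-\V\geq0$ gives $v\in X$ with $\|v-u\|\leq\delta^{1/n}$ and $\|\mathcal G'(v)\|_{X^*}\leq\delta^{(n-1)/n}$. For $s:=\D(v)^{1/n}$ we have
\[
|s-1|\lesssim\delta^{1/n},\qquad\D(v/s)=1,\qquad(n+1)\F'(v/s)=s^{-n}\mathcal G'(v)\,.
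\]
Applying \eqref{eq:stab} to $v/s$ gives $\inf_\phi\|u-\phi\|^n\lesssim\delta$. This is \cite[Theorem 1.3]{GLZ}, the case of large deficit being trivial.
\end{remark}

\end{document}
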